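\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\let\eps=\varepsilon
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\TT{\mathbb T}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\Sch{\mathcal S}
\def\hh{\mathsf h}
\def\qq{\mathsf q}
\def\QQ{\mathsf Q}
\def\xx{\mathsf x}
\def\one{\mathbf 1}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Mixing rates on arbitrary covers]{Mixing rates in infinite measure: the case of arbitrary covers of hyperbolic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Anosov flow, geodesic flow, Sinai billiard, group extension, heat kernel, local limit theorem, decorrelation, infinite measure}

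\begin{abstract}
We study the rate of mixing of an Anosov flow lifted to a cover with an arbitrary deck group. When the lift is centered and topologically mixing, we prove that the correlation function lies between two powers of the heat kernel of the group, uniformly off the diagonal and on all intermediate covers. This gives the order of magnitude of the logarithm of the correlations for the geodesic flow on every infinite regular cover of a closed negatively curved manifold, the universal cover excepted. Every stretched exponential rate with exponent between $1/3$ and $1$ occurs. When the group has polynomial growth, we obtain an expansion of every order, which also describes observables with null integral. This expansion holds as well for nilpotent extensions of the periodic Sinai billiard.
\end{abstract}
\maketitle

\section*{Introduction}
Let $(\phi_t)_t$ be a flow, or the iterates of a map, preserving a measure $\nu$ on a space $M$, and set
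$$C_t(f,g):=\int_Mf.g\circ\phi_t\,d\nu .$$
In the usual chaotic examples with $\nu$ infinite, $C_t(f,g)$ tends to $0$ for localized observables, and mixing becomes a question of rates. One wants to know how fast $C_t(f,g)$ decays, and how much faster it decays when $f$ or $g$ has null integral. We study these two questions when $M$ is a cover of a compact hyperbolic system, with deck group $\Gamma$.

Both are well understood for $\Gamma=\ZZ^d$. The first order is a local limit theorem \cite{SV,OP}. P\`ene \cite{Pene} proved an expansion of every order for the $\ZZ^2$-periodic Sinai billiard with finite horizon, and this was extended to flows in \cite{DNP,CLM}. These works decompose along the characters of $\Gamma$ and follow a simple eigenvalue of a perturbed operator.

This method has no direct analogue for a general group. The dynamical versions of Kesten's criterion \cite{St,DS} decide whether the exponential rate is null, but give no rate on amenable covers. A local limit theorem for some virtually abelian groups is proved in \cite{GT}. In constant curvature one can work with the Laplacian. Katsuda \cite{K1,K2} studies in this way heat kernels and closed geodesics on nilpotent covers, and points out that variable curvature requires other arguments.

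Our main result applies to any group. Let $\hh_t$ be the heat kernel of a Cayley graph of $\Gamma$. For nonnegative observables and $|\gamma|\le t/C$, we prove that
\begin{equation}\label{I1}
C^{-1}\,\hh_t(\gamma)^{C}\le C_t(f,g\circ\gamma^{-1})\le C\,\hh_t(\gamma)^{1/C} .\tag{1}
\end{equation}
So the rate of mixing depends, up to a constant in the exponent, on the group alone. For example, the geodesic flow on a cover whose group is the lamplighter group $(\ZZ/2\ZZ)\wr\ZZ$ satisfies $-\log C_t(f,g)\asymp t^{1/3}$.

When $\Gamma$ has polynomial growth of degree $D$, we go further and prove that, for every $K$,
\begin{equation}\label{I2}
C_t(f,g)=\sum_{j=0}^{K-1}\frac{c_j(f,g)}{t^{\frac D2+j}}+O\big(t^{-\frac D2-K}\big).\tag{2}
\end{equation}
Thus the expansion of \cite{Pene,DNP} is a feature of polynomial growth and does not need commutativity.

Neither proof uses the representation theory of $\Gamma$. Estimate \eqref{I1} comes from a comparison theorem for nonsymmetric random walks. We prove it by integrating the logarithm of one transition kernel against the bridge of the other. Integrating the logarithm of a heat kernel against a weight is an idea of Nash \cite{Nash}, developed further by Norris \cite{Norris}. The use of centering is related to \cite{Mathieu}. For return probabilities of symmetric walks, a sharper comparison is due to Pittet and Saloff-Coste \cite{PS1}. We pass from flows to walks by the regeneration method of \cite{Lalley,Kor}. Estimate \eqref{I2} comes from an energy inequality, which gains a power of $t$ for each finite difference along the deck group. This reduces it to an Edgeworth expansion for smooth test functions. Related results for random walks are in \cite{Alex,Namba}. The temporal distance function is used as in \cite{Dolgo}.

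Section \ref{sec:results} contains the statements. Section \ref{sec:gene} introduces an abstract framework and proves the comparison theorem. Section \ref{sec:coding} puts Anosov flows and billiards into this framework. We prove \eqref{I1} in Section \ref{sec:any} and \eqref{I2} in Section \ref{sec:poly}. The coefficients are constructed in Appendix \ref{sec:coeff}.

\section{Main results for covers of hyperbolic systems}\label{sec:results}
Let $(\bar\phi_t)_t$ be a $C^\infty$ transitive Anosov flow on a closed connected manifold $\bar M$, generated by a vector field $\mathcal X$. Let $\bar\mu$ be the equilibrium state of a H\"older potential. Let $M\to\bar M$ be a connected regular cover with deck group $\Gamma$. We write $\phi_t$ and $\nu$ for the lifts of $\bar\phi_t$ and $\bar\mu$.

Each homomorphism $\xi:\Gamma\to\RR$ is given by the periods of a closed form $\omega_\xi$ on $\bar M$. The cover is said to be {\bf centered} if $\int\omega_\xi(\mathcal X)\,d\bar\mu=0$ for every $\xi$. Without this condition, typical orbits escape at linear speed in an abelian quotient.

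The main example is the geodesic flow of a closed negatively curved manifold, with a cover induced by a regular cover of this manifold. It is centered as soon as $\bar\mu$ is invariant under $v\mapsto-v$, which is the case for the Liouville and Bowen--Margulis measures. If the cover is not the universal one, its fundamental group is a nontrivial normal subgroup of a cocompact group. Its limit set is then the whole boundary, and $(\phi_t)_t$ is topologically mixing \cite{Eb}.

We fix a finite symmetric generating set $S$ of $\Gamma$ containing the identity $e$. We write $|\gamma|$ for the word length, $\mathsf p$ for the uniform probability on $S$, and
$$\hh_t:=e^{-t}\sum_{k\ge0}\frac{t^k}{k!}\,\mathsf p^{*k}.$$

\subsection{Arbitrary covers}
\begin{theorem}\label{ANY}
Assume that the cover is centered and that $(\phi_t)_t$ is topologically mixing on $M$. Let $f,g:M\to[0,+\infty)$ be continuous, compactly supported and not identically null. There exists $C>1$ with the following property. For every $t\ge C$ and every coset $E$ of a subgroup of $\Gamma$ such that $\min_{\gamma\in E}|\gamma|\le t/C$,
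$$C^{-1}\,\hh_t(E)^C\le\sum_{\gamma\in E}C_t(f,g\circ\gamma^{-1})\le C\,\hh_t(E)^{1/C}.$$
\end{theorem}
The choice $E=\{\gamma\}$ gives \eqref{I1}. When $E$ is a subgroup $H$, the sum is a correlation function on the cover $H\backslash M$, which need not be regular. The constant does not depend on $H$. The upper bound extends at once to bounded compactly supported observables of any sign.

\begin{corollary}\label{GEOD}
Consider the geodesic flow, with the Liouville measure, on an infinite regular cover of a closed negatively curved manifold, other than the universal cover. For $f,g$ as above,
$$\log C_t(f,g)\asymp\log\hh_t(e)\quad\mbox{as }t\to+\infty .$$
\end{corollary}
Every finitely generated group is a proper quotient of a surface group, so every known behaviour of $\hh_t(e)$ is a rate of mixing. By \cite{PS2}, $-\log C_t(f,g)$ has order $t^{\frac d{d+2}}$ if $\Gamma=(\ZZ/2\ZZ)\wr\ZZ^d$, and order $t^{\frac d{d+2}}(\log t)^{\frac2{d+2}}$ if $\Gamma=\ZZ\wr\ZZ^d$. By \cite{BZ}, the order $t^a$ occurs for every $a\in[1/3,1]$. We do not determine the multiplicative constants in these estimates.

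\subsection{Covers with polynomial growth}
Consider a small path made of four arcs, alternately in strong stable and strong unstable leaves, which ends on the local orbit of its starting point. The time separating its endpoints is its temporal distance. We say that the flow is {\bf nowhere jointly integrable} if every nonempty open set contains such a path with nonzero temporal distance. This holds for contact Anosov flows \cite[Appendix B]{Liv}, hence for geodesic flows.

\begin{theorem}\label{POLY}
Assume that the cover is centered, that the flow is nowhere jointly integrable and that $\Gamma$ has polynomial growth of degree $D\ge1$. There exists $c>0$ such that, for all $f,g\in C_c^\infty(M)$, there exist numbers $c_j(f,g)$ for which \eqref{I2} holds for every $K$, with
$$c_0(f,g)=c\int_Mf\,d\nu\int_Mg\,d\nu .$$
\end{theorem}
\begin{remark}
If $f$ or $g$ has null integral, then $C_t(f,g)=O(t^{-\frac D2-1})$. Every exponent in \eqref{I2} is the leading one for some observables. Indeed $C_t(\mathcal Xf,g)=-\partial_tC_t(f,g)$, so that
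$$C_t(\mathcal X^jf,g)=\tfrac D2\big(\tfrac D2+1\big)\cdots\big(\tfrac D2+j-1\big)\,c_0(f,g)\,t^{-\frac D2-j}+O\big(t^{-\frac D2-j-1}\big).$$
If $\Gamma$ does not have polynomial growth, then $\hh_t(e)$ decays faster than any power \cite{VSC}. So does $C_t(f,g)$, under the assumptions of Theorem \ref{ANY}.
\end{remark}

Now let $(\bar M,\bar\mu,\bar T)$ be the Sinai billiard with finite horizon, and let $\bar\kappa:\bar M\to\ZZ^2$ be its cell change function, as in \cite[Section 1]{Pene}. A bounded function $u$ is dynamically Lipschitz if $|u(x)-u(x')|\le C\theta^k$, for some $\theta<1$, whenever $x$ and $x'$ are not separated by the singularities of $\bar T^k$ and $\bar T^{-k}$. Let $\Gamma$ be a finitely generated torsion-free nilpotent group with $\Gamma/[\Gamma,\Gamma]=\ZZ^2$, and let $\mathbf s:\ZZ^2\to\Gamma$ be a section of the projection. On $M=\bar M\times\Gamma$, consider the map
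$$T(x,\gamma)=\big(\bar Tx,\gamma\,\mathbf s(\bar\kappa(x))\big).$$
It preserves the product $\nu$ of $\bar\mu$ and the counting measure.

\begin{theorem}\label{BILL}
The conclusion of Theorem \ref{POLY} holds for $\phi_t=T^t$, $t\in\mathbb N$, and for observables which are dynamically Lipschitz on each cell $\bar M\times\{\gamma\}$ and null on all but finitely many cells.
\end{theorem}
For $\Gamma=\ZZ^2$ this is the expansion of \cite{Pene}. For the Heisenberg group, $D=4$, and the central coordinate records the algebraic area swept by the path of visited cells.

\section{General results for group extensions and key ideas}\label{sec:gene}
Let $\A$ be a finite or countable alphabet and let $\sigma$ be the shift on $X=\A^{\mathbb N}$. We use the metric $\theta^{\min\{n:x_n\ne x'_n\}}$, with $\theta\in(0,1)$. Let $\B$ be the Banach space of Lipschitz functions on $X$. The time set $\TT$ is $\RR$ or $\ZZ$. The letters $C,c$ denote positive constants which may change from line to line, and $O(s^{-\infty})$ means $O(s^{-A})$ for every $A$.

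\begin{hypothesis}[Centered Gibbs--Markov extension]\label{H1}
We are given a $\sigma$-invariant probability $m$, with transfer operator $Pu(x)=\sum_ap(ax)u(ax)$ and $p>0$. We are also given $\kappa:\A\to\Gamma$ and $r:X\to\TT$ with $\inf r>0$. If $\TT=\ZZ$, then $r$ depends only on $x_0$. Writing $\kappa(x)=\kappa(x_0)$, we assume that:
\begin{itemize}
\item $\log p(a\,\cdot)$ and $r(a\,\cdot)$ are Lipschitz, uniformly in $a\in\A$;
\item $|\kappa|\le Cr$, and $r$ has an exponential moment;
\item $\kappa(\A)$ generates $\Gamma$, and $\int\xi(\kappa)\,dm=0$ for every homomorphism $\xi:\Gamma\to\RR$.
\end{itemize}
\end{hypothesis}
We set $\bar r=\int r\,dm$, $\Pi u=\int u\,dm$ and $Z=(\kappa,r)\in\Gamma\times\TT$. We write $Z_n=(\kappa_n,r_n)=Z\cdot Z\circ\sigma\cdots Z\circ\sigma^{n-1}$ and $p_n=\prod_{j<n}p\circ\sigma^j$. The following facts are standard \cite{AD}. Uniformly over words $w$ of any length $n$, the functions $\log p_n(w\,\cdot)$ and $r_n(w\,\cdot)$ are Lipschitz, $p_n(wx)\asymp m[w]$ and $m[ww']\asymp m[w]m[w']$. Moreover $P^n-\Pi$ decays exponentially on $\B$.

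The skew product $\tilde\sigma(x,z)=(\sigma x,Z(x)^{-1}z)$ on $X\times(\Gamma\times\TT)$ has transfer operator
$$\mathcal PF(x,z)=\sum_ap(ax)F(ax,Z(ax)z).$$
We use a Poisson clock:
\begin{equation}\label{CLOCK}
\sum_{n\ge0}\mathcal P^n=\int_0^\infty e^{s(\mathcal P-1)}\,ds,\qquad e^{s(\mathcal P-1)}F(x,z)=\EE_x\big[F(x_s,(\kappa_s,r_s)z)\big].
\end{equation}
Here $(x_s,\kappa_s,r_s)$ is the jump process with generator $\mathcal P-1$ started at $(x,e,0)$.

Let $\hat m$ be the extension of $m$ to $\hat X=\A^\ZZ$. For a past $y=(\dots y_2y_1)$, set
$$\Delta_y(x,x')=\sum_{j\ge1}\big(r(y_j\dots y_1x)-r(y_j\dots y_1x')\big).$$
If $\TT=\RR$, let $\mathfrak d(b)$ be the $L^2$ norm of $e^{ib(\Delta_y-\Delta_{y'})(x,x')}-1$. Here $y,y',x,x'$ are independent and distributed as the past or the future under $\hat m$. If $\TT=\ZZ$, let $\mathfrak d(b)=|e^{ib}-1|$. The frequency $b$ ranges over $\RR$ in the first case and over $[-\pi,\pi]$ in the second.

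\begin{hypothesis}[Aperiodicity]\label{H2}
If $\TT=\RR$, then $\mathfrak d(b)\ge c\min(|b|,|b|^{-C})$ for all $b\ne0$. If $\TT=\ZZ$, then the elements $Z(a)$ generate $\Gamma\times\ZZ$.
\end{hypothesis}
Let $\Sch(\Gamma\times\TT,\B)$ be the Schwartz space: its elements decay faster than any power, together with their time derivatives if $\TT=\RR$. We write $\|\cdot\|_\Sch$ for a continuous seminorm on a Schwartz space. It may depend on the order of the expansion considered.

\begin{theorem}\label{RENEW}
Assume Hypotheses \ref{H1} and \ref{H2}, with $\Gamma$ torsion-free nilpotent of growth degree $D\ge1$. There exist continuous linear maps $\mathfrak c_j:\Sch(\Gamma\times\TT,\B)\to\B$ such that, for every $K$, uniformly in $x$ and $t\ge1$,
$$\sum_{n\ge0}\mathcal P^nF(x,e,-t)=\sum_{j<K}\mathfrak c_j(F)(x)\,t^{-\frac D2-j}+O\big(\|F\|_\Sch\,t^{-\frac D2-K}\big).$$
Moreover $\mathfrak c_0(F)$ is a fixed positive multiple of the integral of $F$.
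\end{theorem}
This is proved in Section \ref{sec:poly}. We now turn to the key result for arbitrary groups. A probability $\qq$ on $\Gamma$ is called {\bf admissible} if it charges every element of $S$, has an exponential moment, and satisfies $\sum\qq(\gamma)\xi(\gamma)=0$ for every homomorphism $\xi:\Gamma\to\RR$. Then
$$\qq^\sharp:=\sum_{k\ge0}2^{-k-1}\qq^{*k}$$
is admissible too. Since $\qq^\sharp\ge\frac12\qq*\qq^\sharp=\frac12\qq^\sharp*\qq$, we have
\begin{equation}\label{HARNACK}
(\qq^\sharp)^{*n}(yEy')\le C(\qq^\sharp)^{*n}(E)\qquad(n\ge1,\ y,y'\in S,\ E\subset\Gamma).
\end{equation}

\begin{theorem}\label{COMP}
Let $\qq,\qq'$ be admissible and let $\Lambda>1$. There exists $C$ such that, for every coset $E$ of a subgroup of $\Gamma$ and all $N,N'\ge2$ with $N/\Lambda\le N'\le\Lambda N$,
$$(\qq'^\sharp)^{*N'}(E)\ge\tfrac12\big(\qq^{*N}(E)\big)^C .$$
\end{theorem}
\begin{proof}
We may assume that $\qq^{*N}(E)>0$. Write $E=H\gamma_0$. The group acts on the right on $V=H\backslash\Gamma$, and a measure acts on functions by $\qq u(z)=\sum_\gamma\qq(\gamma)u(z\gamma)$. Set $z_0=H$, $z_1=H\gamma_0$, $\QQ=\qq'^\sharp$ and
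$$h_j=\log(\QQ^j\one_{z_1}),\qquad j\ge1 .$$
We must bound $h_{N'}(z_0)$ from below, and we know that $h_1(z_1)\ge-\log2$.

Let $|\nabla h|(z)=\max_{y\in S}|h(zy)-h(z)|$. By \eqref{HARNACK}, $|\nabla h_j|\le L$ for a constant $L$. For $\varphi\ge0$ with $\|\varphi\|_{\ell^2(V)}=1$ and for $h$ with $|\nabla h|\le L$, set
$$\mathcal I=\mathcal I(\varphi)=\sum_z|\nabla\varphi|^2,\qquad\mathcal J=\mathcal J(\varphi,h)=\sum_z\varphi^2|\nabla h|^2 .$$
No constant below depends on $V$.

\emph{Step 1: use of the centering.} We have $\|\varphi(\cdot\gamma)-\varphi\|_2\le|\gamma|\sqrt{\mathcal I}$. Hence $\|\varphi\,|\nabla h|(\cdot\gamma)\|_2\le\sqrt{\mathcal J}+L|\gamma|\sqrt{\mathcal I}$. Summing along a geodesic word gives
\begin{equation}\label{SQ}
\sum_z\varphi(z)^2|h(z\gamma)-h(z)|^2\le C|\gamma|^4(\mathcal I+\mathcal J).
\end{equation}
Let $\mathfrak b(\gamma)=\sum_z\varphi(z)^2(h(z\gamma)-h(z))$ and $\mathcal K=\sqrt{\mathcal I\mathcal J}+\mathcal I$. For $y\in S$,
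$$\mathfrak b(\gamma y)-\mathfrak b(\gamma)-\mathfrak b(y)=\sum_z\big(\varphi(z\gamma^{-1})^2-\varphi(z)^2\big)\big(h(zy)-h(z)\big).$$
Since $|a^2-b^2|\le2b|a-b|+|a-b|^2$ for $b\ge0$, this is $O(|\gamma|^2\mathcal K)$. Thus, for $y_i\in S$,
\begin{equation}\label{DEFECT}
\Big|\mathfrak b(y_1\cdots y_k)-\sum_i\mathfrak b(y_i)\Big|\le Ck^3\mathcal K .
\end{equation}
To each word in $S$ associate the vector of $\RR^S$ which counts its letters. The vectors of the words representing $e$ span a subspace $\mathcal W$, and finitely many of them suffice. As $\mathfrak b(e)=0$, \eqref{DEFECT} shows that the linear form $(\mathfrak b(y))_{y\in S}$ has norm $O(\mathcal K)$ on $\mathcal W$. Choose a geodesic word for each $\gamma$. A linear form vanishing on $\mathcal W$ defines a homomorphism $\Gamma\to\RR$, so the $\qq$-average of the vectors of these words belongs to $\mathcal W$. Averaging \eqref{DEFECT}, we get
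\begin{equation}\label{SECTOR}
\Big|\sum_\gamma\qq(\gamma)\mathfrak b(\gamma)\Big|\le C\big(\sqrt{\mathcal I\mathcal J}+\mathcal I\big).
\end{equation}
The same holds with $\QQ$ in place of $\qq$.

\emph{Step 2: one step of $\QQ$.} Fix $z$. Let $Y=h_j(z\gamma)-h_j(z)$, where $\gamma$ has law $\QQ$, and let $\Psi(a)=e^a-1-a$. Then
$$h_{j+1}(z)-h_j(z)=\EE Y+\log\big(1+\EE\Psi(Y-\EE Y)\big).$$
The measure $\QQ$ charges $e$ and every $y\in S$. So $|Y-\EE Y|\ge\frac12|\nabla h_j|(z)$ with a probability bounded from below. As $|\nabla h_j|\le L$, the logarithm is at least $c|\nabla h_j|(z)^2$. Together with \eqref{SECTOR}, this gives
\begin{equation}\label{GAIN}
\sum_z\varphi^2(h_{j+1}-h_j)\ge c_1\mathcal J(\varphi,h_j)-C\mathcal I(\varphi),\qquad c_1>0 .
\end{equation}

\emph{Step 3: one step of the bridge.} Let $\gamma_1,\dots,\gamma_N$ be independent with law $\qq$, conditioned on $\gamma_1\cdots\gamma_N\in E$. The conditioned law has relative entropy $\xx:=-\log\qq^{*N}(E)$. Let $\varphi_n^2$ be the law of $\zeta_n=z_0\gamma_1\cdots\gamma_n$, so that $\varphi_0=\one_{z_0}$ and $\varphi_N=\one_{z_1}$. These laws have exponential tails, which justifies the sums below.

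Let $k_n$ be the sum of two relative entropies: that of $(\zeta_n,\gamma_{n+1})$ with respect to $\varphi_n^2\otimes\qq$, and that of $(\zeta_{n+1},\gamma_{n+1})$ with respect to $\varphi_{n+1}^2\otimes\qq$. The law of $\gamma_{n+1}$ given the earlier steps depends only on $\zeta_n$. Its law given the later steps depends only on $\zeta_{n+1}$. The chain rule, applied in both directions, therefore gives
$$\sum_{n=0}^{N-1}k_n=2\xx .$$
Relative entropy dominates the squared Hellinger distance. Hence $\qq(\gamma)\|\varphi_{n+1}(\cdot\gamma)-\varphi_n\|_2^2\le4k_n$. Taking $\gamma\in S$, we obtain
\begin{equation}\label{FISHER}
\|\varphi_{n+1}-\varphi_n\|_2^2+\mathcal I(\varphi_n)+\mathcal I(\varphi_{n+1})\le Ck_n .
\end{equation}
Now let $Y(z,\gamma)=h(z\gamma)-h(z)$, so that $\sum(\varphi_{n+1}^2-\varphi_n^2)h=\EE Y(\zeta_n,\gamma_{n+1})$. Write $\EE'$ for the expectation under $\varphi_n^2\otimes\qq$. For small $\lambda>0$, the entropy inequality gives
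$$\pm\lambda\EE Y\le k_n+\log\EE'e^{\pm\lambda Y}\le k_n\pm\lambda\EE'Y+\lambda^2\EE'\big[Y^2e^{\lambda L|\gamma|}\big].$$
By \eqref{SQ}, \eqref{SECTOR}, \eqref{FISHER} and the exponential moment of $\qq$,
\begin{equation}\label{LOSS}
\Big|\sum_z(\varphi_{n+1}^2-\varphi_n^2)h\Big|\le C\lambda\mathcal J(\varphi_n,h)+C\lambda^{-1}k_n .
\end{equation}

\emph{Step 4: conclusion.} Let $n_j=\lceil N(N'-j)/(N'-1)\rceil$ and $G_j=\sum_z\varphi_{n_j}^2h_j$, for $1\le j\le N'$. Then $G_1=h_1(z_1)$ and $G_{N'}=h_{N'}(z_0)$. The differences $n_j-n_{j+1}$ are bounded, and each value is taken by boundedly many $n_j$.

To pass from $G_j$ to $G_{j+1}$, we first replace $\varphi_{n_j}$ by $\varphi_{n_{j+1}}$ using \eqref{LOSS}. We then replace $h_j$ by $h_{j+1}$ using \eqref{GAIN}. Since $\mathcal J(\varphi,h)\le2\mathcal J(\varphi',h)+2L^2\|\varphi-\varphi'\|_2^2$, we get from \eqref{FISHER}
$$G_{j+1}-G_j\ge(c_1-C\lambda)\mathcal J(\varphi_{n_{j+1}},h_j)-C\lambda^{-1}\sum_{n_{j+1}-1\le n\le n_j}k_n ,$$
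with $k_{-1}=k_N=0$. Fix $\lambda<c_1/C$ and sum over $j$. This gives $h_{N'}(z_0)\ge-\log2-C\xx$.
\end{proof}

\section{Markov partitions and Young towers}\label{sec:coding}
By \cite{Bowen,BR}, the flow $(\bar\phi_t)_t$ is the image of a suspension over a transitive subshift of finite type. The coding map is H\"older and almost everywhere one-to-one, and $\bar\mu$ comes from a Gibbs measure. The symbols are arbitrarily small rectangles, each of which is the closure of its interior in a cross-section.

We move the section along the flow so that the roof function depends only on the future \cite[Proposition 1.2]{PP}. After replacing the roof by a Birkhoff average, which is cohomologous to it, we may assume it positive. We lift each rectangle to $M$, so that each transition carries an element of $\Gamma$. Finally we induce on one symbol $\mathfrak o$. The alphabet $\A$ consists of the first return words, and $r$ and $\kappa$ are the time and the group element of a return.

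For the billiard, we take for $(X,m,\sigma)$ the base of the quotient Young tower \cite{young}, as recalled in \cite[Section 3]{Pene}. Here $r$ is the return time, and $\kappa$ is the product of the elements $\mathbf s(\bar\kappa)$ along a return.

In both cases the first two items of Hypothesis \ref{H1} hold, and so does the centering. There is a continuous map $\zeta:\hat X\to M$ such that $\phi_{r(x)}\zeta(x)=\kappa(x)\zeta(\sigma x)$. The map
$$\Theta(x,\gamma,t)=\gamma^{-1}\phi_t\zeta(x)$$
satisfies $\Theta\circ\tilde\sigma=\Theta$. It sends the restriction of $\bar r^{-1}\hat m\otimes d\gamma\otimes dt$ to $\{0\le t<r(x)\}$ onto $\nu$. For flows, this is an isomorphism modulo null sets.

Let $\beta$ be a nondecreasing step function from $0$ to $1$. It is smooth and constant outside $[-1,1]$ if $\TT=\RR$, and equal to $\one_{[0,\infty)}$ if $\TT=\ZZ$. For an observable $f$, set
$$\hat f(x,\gamma,t)=\big(\beta(t)-\beta(t-r(x))\big)f(\Theta(x,\gamma,t)).$$
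A telescoping sum gives $f\circ\Theta=\sum_{n\in\ZZ}\hat f\circ\tilde\sigma^n$. Writing $z+t$ for a shift of the time coordinate, we obtain
\begin{equation}\label{KEY}
C_t(f,g)=\frac1{\bar r}\sum_{n\in\ZZ}\int\hat f(x,z)\,\hat g\big(\tilde\sigma^n(x,z+t)\big)\,d\hat m(x)\,dz .
\end{equation}
Let $f$ be as in Theorem \ref{POLY} or Theorem \ref{BILL}. Then $\hat f$ is supported in $\{-1\le t\le r(x)+1,\ |\gamma|\le Cr(x)\}$. Up to increasing $\theta$, the function $\hat f$ and each of its time derivatives are bounded, and vary by $O(\theta^k)$ when $x_{-k},\dots,x_k$ are fixed.

\begin{proposition}\label{MODEL}
{\rm(a)} Under the assumptions of Theorem \ref{ANY}, let $v,v'$ be words, $\gamma\in\Gamma$ and $\eps>0$. For every large $t$, there exist $n\ge|v|$ and $x\in[v]\cap\sigma^{-n}[v']$ such that $\kappa_n(x)=\gamma$ and $|r_n(x)-t|<\eps$. In particular Hypothesis \ref{H1} holds.

{\rm(b)} Hypotheses \ref{H1} and \ref{H2} hold under the assumptions of Theorem \ref{BILL}. They also hold under those of Theorem \ref{POLY} if $\Gamma$ is torsion-free nilpotent.
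\end{proposition}
\begin{proof}
(a) For an interval $I$, the set $\Theta([v]\times\{\gamma\}\times I)$ contains a nonempty open set, up to a null set. The measure $\nu$ has full support. By topological mixing, for every large $t$, the image under $\phi_t$ of one such set meets another in positive measure. Since $\Theta$ induces an isomorphism, this is the assertion.

(b) We use the fact that a proper subgroup of a finitely generated nilpotent group lies in the kernel of a homomorphism onto a cyclic group of prime order.

For flows, suppose that such a homomorphism vanished on $\kappa(\A)$. It would define a connected finite cover of $\bar M$ on which the lifted measure is not ergodic. But the lifted flow is Anosov with dense periodic orbits, hence transitive, and the normalized lifted measure is the equilibrium state of the lifted potential. This is a contradiction.

The function $\Delta_y(x,x')-\Delta_{y'}(x,x')$ is, up to sign, the temporal distance of the quadrilateral in the rectangle $\mathfrak o$ with pasts $y,y'$ and futures $x,x'$. It extends to a H\"older function of all the pasts and futures of the subshift at $\mathfrak o$. Consider the quadrilaterals with vertices in a small connected product set inside the rectangle. On them the temporal distance is continuous, takes the value $0$, and is not identically null. So its range contains an interval $[-t_0,t_0]$.

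If $|b|\le\pi/t_0$, the set where it is close to $t_0/2$ gives $\mathfrak d(b)\ge c|b|$. If $|b|>\pi/t_0$, it takes the value $\pi/b$. Then $|e^{ib(\Delta_y-\Delta_{y'})}-1|\ge1$ on a product of cylinders of the subshift of length $O(\log(2+|b|))$. By the Gibbs property, $\mathfrak d(b)\ge c|b|^{-C}$.

For the billiard, suppose that the $Z(a)$ generate a proper subgroup of $\Gamma\times\ZZ$. Then they are annihilated by a nontrivial character $(u,b)$ of the abelianization $\ZZ^2\times\ZZ$. The transfer operator of the tower, twisted by $e^{iu\cdot\bar\kappa}$, then has a bounded locally constant eigenfunction with eigenvalue $e^{-ib}$. By \cite{SV} and \cite[Proposition 4.1]{Pene}, the tower can be chosen so that this operator has spectral radius less than $1$ for $u\notin2\pi\ZZ^2$, and has $1$ as its only peripheral eigenvalue for $u=0$. So the character is trivial, a contradiction.
\end{proof}

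\section{Proof of our main result for arbitrary covers}\label{sec:any}
In this section we work under the assumptions of Theorem \ref{ANY}. Fix $x^*\in X$. For a word $W$ of length $n$, set $r(W)=r_n(Wx^*)$ and $\kappa(W)=\kappa_n(Wx^*)$. Then $r(WW')=r(W)+r(W')+O(1)$.

\subsection{Regeneration}
The next lemma follows \cite{Lalley,Kor}.
\begin{lemma}\label{REGEN}
There exist $q_0\in(0,1)$ and i.i.d.\ nonempty words $B_1,B_2,\dots$ whose concatenation has law $m$, with the following properties. The length of $B_1$ is geometric with parameter $q_0$, every nonempty word has positive probability, $r(B_1)$ has an exponential moment, and
$$\sum_{k\ge1}\PP(B_1\cdots B_k=W)=q_0\,m[W]\quad\mbox{for every nonempty word }W.$$
\end{lemma}
\begin{proof}
Let $\mathcal C$ be the set of probability densities $u$ on $(X,m)$ such that $\Lip(\log u)\le A$. Suppose that $x$ has density $u\in\mathcal C$. Given $x_0=a$, the sequence $\sigma x$ has a density $u'$ proportional to $p(a\,\cdot)u(a\,\cdot)$. If $A$ is large, then $\Lip(\log u')\le A':=C+\theta A<A$, and $u'\ge e^{-A'}$. For small $q_0$, we can therefore write $u'=q_0+(1-q_0)u''$ with $u''\in\mathcal C$.

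Starting from $u=1$, we reveal the letters one at a time. After each of them we choose one of the two terms, and we end the current block when the first term is chosen. This happens with probability $q_0$ whatever has been revealed, and the remaining sequence then has law $m$. This gives the independence, the geometric law and the formula. Given the past, the next letter is $a$ with probability $\asymp m[a]$, which gives the two other assertions.
\end{proof}
Let $\qq$ be the law of $\kappa(B_1)$ and let $\QQ=\qq^\sharp$. By Proposition \ref{MODEL}(a), $\qq$ has full support. It is centered, as one sees by comparing the laws of large numbers for blocks and for letters. So $\qq$ is admissible.

\subsection{Words with prescribed group element and time}
Set
$$\mathcal N_R(E,t)=\sum\big\{m[W]\ :\ \kappa(W)\in E,\ |r(W)-t|\le R\big\},\qquad\xx=1-\log\hh_t(E).$$
If $E$ contains an element of length at most $t$, then $\hh_t(E)\ge e^{-t}|S|^{-t}$. So $\xx\le Ct$ for $t\ge1$.

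\begin{proposition}\label{WORDS}
There exists $R_0$ with the following property. For all $R\ge R_0$ and $\gamma,\gamma'\in\Gamma$, there exists $C$ such that, if $t\ge C$, if the coset $E$ contains an element of length at most $t/C$ and if $t'\in[t/2,2t]$, then
$$\mathcal N_{R_0}(E,t')\ge e^{-C\xx}\qquad\mbox{and}\qquad\mathcal N_R(\gamma E\gamma',t)\le Ce^{-\xx/C}.$$
\end{proposition}
\begin{proof}
\emph{Step 1: the random walk.} We claim that, for $N\asymp t$,
\begin{equation}\label{WALK}
e^{-C\xx}\le\QQ^{*N}(E)\le Ce^{-c\xx}.
\end{equation}
The lower bound is Theorem \ref{COMP} applied to the pair $(\hh_1,\qq)$, since $\hh_{\lceil t\rceil}\ge e^{-1}\hh_t$. Theorem \ref{COMP} applied to the pair $(\QQ,\mathsf p)$ reduces the upper bound to the same bound for
$$(\mathsf p^\sharp)^{*n}(E)=\int_0^\infty\mathfrak g_n(s)\hh_s(E)\,ds,\qquad n=\lfloor t\rfloor,\quad\mathfrak g_n(s)=\frac{e^{-s}s^{n-1}}{(n-1)!}.$$
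The Cauchy--Schwarz inequality, applied to two Poisson laws, gives $\hh_s(E)\le\hh_t(E)^{1/2}e^{(s-t)^2/2t}$. For $y\le\sqrt t$, the density $\mathfrak g_n$ gives mass at most $Ce^{-cy^2}$ to $\{|s-t|>y\sqrt t\}$. So the integral is at most $Ce^{-\xx/2+y^2/2}+Ce^{-cy^2}$. The choice $y^2=\min(\xx/2,t)$ proves \eqref{WALK}. By \eqref{HARNACK}, the upper bound also holds for $\gamma E\gamma'$.

\emph{Step 2: the clock.} Let the blocks arrive at the times of a Poisson process of rate $1$. Let $W_s$ be the concatenation of those which have arrived by time $s$. By Lemma \ref{REGEN}, for $t>R$,
\begin{gather}
q_0\,\mathcal N_R(E,t)=\int_0^\infty\PP\big(\kappa(W_s)\in E,\ |r(W_s)-t|\le R\big)\,ds,\label{NINT}\\
\QQ^{*N}(E)=\int_0^\infty\mathfrak g_N(s)\,\PP(\kappa(W_s)\in E)\,ds.\label{QINT}
\end{gather}
Let $\varrho=\bar r/q_0$. For $s\asymp t$ and $1\le y\le\sqrt t$,
\begin{equation}\label{BERN}
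\PP\big(|r(W_s)-\varrho s|>y\sqrt t\big)\le Ce^{-cy^2}.
\end{equation}
Indeed, the length of $W_s$ is a compound Poisson variable with geometric jumps. Moreover $r-\bar r$ is the sum of a bounded coboundary and of a reverse martingale difference with bounded conditional exponential moment. Bernstein's inequality applies to both, in its maximal form for the second.

By Proposition \ref{MODEL}(a), there is a nonempty word $B_*$ with $\kappa(B_*)=e$. Replacing it by a power, we may assume that inserting it anywhere in a word increases $r(\cdot)$ by an amount in $[1,R_0]$. This defines $R_0$.

Let $q_*=\PP(B_1=B_*)$. The blocks equal to $B_*$ in $W_s$ are independent of the others. Their number $J$ is Poisson with mean $q_*s$, and they arrive at the first $J$ terms of a sequence of independent uniform times in $[0,s]$. Let $\mathcal F$ be generated by this whole sequence and by the other blocks with their arrival times. Then $\kappa(W_s)$ is $\mathcal F$-measurable, $J$ is independent of $\mathcal F$, and $r(W_s)=\tau(J)$. Here $\tau$ is an $\mathcal F$-measurable function with increments in $[1,R_0]$.

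Set $\tau_s=\tau(\lfloor q_*s\rfloor)$. Since $|\tau_s-r(W_s)|\le R_0|J-\lfloor q_*s\rfloor|$, the variable $\tau_s$ also satisfies \eqref{BERN}. For $s\asymp t$, Stirling's formula gives
\begin{gather}
\PP\big(|r(W_s)-t|\le R\,\big|\,\mathcal F\big)\le Ct^{-1/2},\label{UP}\\
\PP\big(|r(W_s)-t'|\le R_0\,\big|\,\mathcal F\big)\ge ct^{-1/2}e^{-C(\tau_s-t')^2/t}\quad\mbox{if }|\tau_s-t'|\le q_*s/4.\label{DOWN}
\end{gather}

\emph{Step 3: upper bound.} Choose $y\ge1$ with $y^2\asymp\xx$ and $y\le\sqrt t/(2\varrho)$. Let $I=[s_-,s_+]$, with $s_\pm=t/\varrho\pm y\sqrt t$.

The set $\{s:|r(W_s)-t|\le R\}$ is a union of boundedly many holding intervals of the clock, whose indices depend only on the blocks. So its length is bounded in $L^2$. It is contained in $I$ unless $r(W_{s_-})\ge t-C$ or $r(W_{s_+})\le t+C$. By \eqref{BERN} and the Cauchy--Schwarz inequality, the complement of $I$ contributes at most $Ce^{-cy^2}$ to \eqref{NINT}.

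On $I$ we have $\sum_{N\in I}\mathfrak g_N(s)\ge c$. Hence, by \eqref{UP}, \eqref{QINT} and Step 1,
$$\mathcal N_R(\gamma E\gamma',t)\le Ct^{-1/2}\sum_{N\in I}\QQ^{*N}(\gamma E\gamma')+Ce^{-cy^2}\le Cye^{-c\xx}+Ce^{-cy^2}\le Ce^{-c\xx}.$$

\emph{Step 4: lower bound.} Let $N=\lfloor t'/\varrho\rfloor$ and $y^2=A\xx$. Suppose first that $\xx\le c_2t$, where $c_2$ is small in terms of $A$. Restrict the integral \eqref{QINT} to $|s-N|\le y\sqrt t$, and the probability to the event $|\tau_s-t'|\le(2\varrho+1)y\sqrt t$. By \eqref{BERN}, this removes at most $Ce^{-cy^2}$. If $A$ is large, this is less than half of the lower bound in \eqref{WALK}. Since $\mathfrak g_N\le Ct^{-1/2}$, we obtain from \eqref{DOWN} and \eqref{NINT}
$$\mathcal N_{R_0}(E,t')\ge ce^{-Cy^2}\QQ^{*N}(E)\ge e^{-C\xx}.$$

Suppose now that $\xx>c_2t$. For each element of $S$, fix a word with this group element. A shortest element of $E$ is then $\kappa(W)$, where $W$ is a concatenation of at most $t/C$ of these words. If $C$ is large, then $r(W)\le t'$. Append copies of $B_*$ until $r$ is within $R_0$ of $t'$. The resulting word has measure at least $e^{-Ct}\ge e^{-C\xx/c_2}$.
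\end{proof}

\subsection{Proof of Theorem \ref{ANY}}
\emph{Upper bound.} The supports of $f$ and $g$ are covered by finitely many lifted flow boxes of the Markov family. So $\sum_{\gamma\in E}C_t(f,g\circ\gamma^{-1})$ is bounded by a constant times the total measure of the words of the subshift whose time is $t+O(1)$ and whose group element lies in $\Gamma'E\Gamma'$, for a fixed finite set $\Gamma'$. Extend each of these words at both ends by fixed paths to $\mathfrak o$. This gives a word in the alphabet $\A$ of comparable measure, and the correspondence is boundedly many to one. The sum is thus at most a constant times a fixed finite sum of terms $\mathcal N_R(\gamma E\gamma',t)$. Proposition \ref{WORDS} applies.

\emph{Lower bound.} The function $f\circ\Theta$ is bounded from below on the product of a cylinder of $\hat X$, a group element and an interval. After applying a power of $\tilde\sigma^{-1}$ and shrinking, we may assume that this set is $[v]\times\{\gamma_1\}\times I_1$, with $[v]$ one-sided and $|I_1|<\inf r$. Its images under the powers of $\tilde\sigma$ are then disjoint. We obtain $[v']\times\{\gamma_2\}\times I_2$ from $g$ in the same way. Hence, for some $t_0\in\RR$ and $\eps>0$,
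\begin{equation}\label{BOX}
\sum_{\gamma\in E}C_t(f,g\circ\gamma^{-1})\ge c\sum_{n\ge0}m\big\{x\in[v]\cap\sigma^{-n}[v']:\ \kappa_n\in\gamma_1E\gamma_2^{-1},\ |r_n-t-t_0|<\eps\big\}.
\end{equation}
By Proposition \ref{MODEL}(a), there is a word $v_1$ beginning with $v$ such that $\kappa(v_1)=\gamma_1$. Choose a word $u$ so long that, for every word $w$, the quantity $r_{|w|}(wux)$ varies by less than $\eps/2$ with $x$.

Let $W$ be counted in $\mathcal N_{R_0}(E,t-t_1)$, where $t_1$ is a large constant. The remaining time
$$\tau=t+t_0-r_{|v_1W|}(v_1Wux^*)$$
lies in an interval centered at $t_1$ whose length does not depend on $t_1$. We apply Proposition \ref{MODEL}(a) and the compactness of this interval. We get finitely many pairs $(v_2,n)$ such that, for each such $\tau$, one of them satisfies
$$[v_2]\subset[u]\cap\sigma^{-n}[v'],\qquad\kappa_n=\gamma_2^{-1}\ \mbox{ and }\ |r_n-\tau|<\eps/2\ \mbox{ on }[v_2].$$
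The cylinder $[v_1Wv_2]$ is then contained in the set of index $|v_1W|+n$ in \eqref{BOX}. Its measure is at least $c\,m[W]$. For a given index, a point belongs to boundedly many of these cylinders. So \eqref{BOX} is at least $c\,\mathcal N_{R_0}(E,t-t_1)$, and Proposition \ref{WORDS} ends the proof.\qed

\section{Proofs of our main results in the polynomial growth case}\label{sec:poly}
Until Subsection \ref{sub:end}, we work under the assumptions of Theorem \ref{RENEW}.

Let $G$ be the Mal'cev completion of $\Gamma$. We use Mal'cev coordinates of the second kind, adapted to $\Gamma$ and to the lower central series \cite[Chapter 5]{CG}. They identify $G$ with $\RR^d$, $\Gamma$ with $\ZZ^d$ and the Haar measure with the Lebesgue measure. The $i$-th coordinate has a weight $w_i\in\{1,\dots,w\}$. The $i$-th coordinates of $zz'$ and of $z^{-1}$ are polynomials of weighted degree at most $w_i$. By \cite{Guiv}, $|\gamma|\asymp\max_i|\gamma_i|^{1/w_i}$, and the ball $B(R)$ of $\Gamma$ has cardinality $\asymp R^D$, with $D=\sum_{i=1}^dw_i$.

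On $G\times\RR$, time is a central coordinate $z_0$ of weight $1$. Set $\delta_\eps z=(\eps^{w_i}z_i)_i$ and
$$z\cdot_\eps z'=\delta_\eps(\delta_\eps^{-1}z\ \delta_\eps^{-1}z').$$
This law and its inverse are polynomial in $(\eps,z,z')$. For $\eps=0$ it is the graded group law, whose Lie algebra is generated by the directions of weight $1$. We write $Y_s=(\kappa_s,r_s-s\bar r)$.

\subsection{Moments and energy estimates}
\begin{lemma}\label{MOM}
For every $q\ge1$, $\sup_x\EE_x[|\kappa_s|^q+|r_s-s\bar r|^q]\le C(1+s)^{q/2}$.
\end{lemma}
\begin{proof}
The generator $\mathcal P-1-\bar r\partial_0$ of $(x_s,Y_s)$ is bounded on the space of $\B$-valued polynomials of weighted degree at most $k$. Write it as $(P-1)+\mathcal M$. The operator $\mathcal M$ lowers the degree. The part which lowers it by exactly $1$ is linear in the coordinates of weight $1$ of $Z$. So, by the centering, $\Pi\mathcal M\Pi$ lowers the degree by at least $2$.

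The Duhamel series in powers of $\mathcal M$ is finite. In each term, write $e^{s'(P-1)}=\Pi+O(e^{-cs'})$ and expand. A product with $i\ge1$ factors $\Pi$ contributes $O((1+s)^{i-1})$. The degree drops by at least $2$ between two consecutive factors $\Pi$, so this product is null unless $2(i-1)\le k$. Hence a polynomial in $Y_s$ of weighted degree $k$ has expectation $O((1+s)^{k/2})$. We apply this to even powers of the coordinates.
\end{proof}

For Lipschitz $u:X\to\ell^2(\Gamma)$, set $\|u\|=\sup|u|+\Lip(u)$ and $\bar u=\int u\,dm$, and let $\|u\|_2$ be the norm in $L^2(m,\ell^2(\Gamma))$. For $h\in\ell^2(\Gamma)$, set $\pi(\gamma)h=h(\gamma\,\cdot)$ and $|\nabla h|=\max_{y\in S}|\pi(y)h-h|$. Define
$$P_bu=P(e^{ibr}\pi(\kappa)u),\qquad U_b(s)=e^{s(P_b-1)},\qquad\mathcal E_b(u)=\|e^{ibr}\pi(\kappa)u-u\circ\sigma\|_2^2 .$$
Then
\begin{equation}\label{LY}
\frac d{ds}\|U_b(s)u\|_2^2=-\mathcal E_b(U_b(s)u),\qquad\|U_b(s)u\|\le C(1+|b|)\big(e^{-cs}\|u\|+\|u\|_2\big).
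\end{equation}
The identity holds because $P_b$ is the adjoint of the isometry $u\mapsto e^{-ibr}\pi(\kappa)^{-1}u\circ\sigma$. The inequality follows from $\|P_b^nu\|\le C(1+|b|)(\theta^n\|u\|+\|u\|_2)$. This is the usual Doeblin--Fortet inequality, which uses only the distortion bounds and $\sum_{|v|=n}m[v]\sup_{[v]}|u|\le\|u\|_2+\theta^n\Lip(u)$.

\begin{lemma}\label{POINC}
For every $n\ge1$,
\begin{align}
\|u-\bar u\|_2+|\nabla\bar u|&\le C\big(n\mathcal E_0(u)^{1/2}+\theta^n\|u\|\big),\label{P1}\\
\mathfrak d(b)\|u\|_2&\le C\big(n\mathcal E_b(u)^{1/2}+(1+|b|)\theta^n\|u\|\big).\label{P2}
\end{align}
\end{lemma}
\begin{proof}
Let $\mathcal D=n\mathcal E_b(u)^{1/2}+\theta^n\|u\|$. Iterating the isometry above gives
$$\sum_{|v|=n}m[v]\int\big|e^{ibr_n(vx)}\pi(\kappa(v))u(vx)-u(x)\big|^2dm(x)\le Cn^2\mathcal E_b(u).$$
Let $\Delta_v(x,x')=r_n(vx)-r_n(vx')$. Since $|u(vx)-u(vx')|\le\theta^n\|u\|$, we deduce
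\begin{equation}\label{HOL}
\sum_{|v|=n}m[v]\iint\big|u(x)-e^{ib\Delta_v(x,x')}u(x')\big|^2dm(x)\,dm(x')\le C\mathcal D^2 .
\end{equation}

Suppose that $b=0$ or $\TT=\ZZ$. The phase in \eqref{HOL} is then trivial, so $\|u-\bar u\|_2\le C\mathcal D$. Restricting the integral $\mathcal E_b(u)$ to $[a]$, we get $|e^{ibr(a)}\pi(\kappa(a))\bar u-\bar u|\le C_a\mathcal D$. Each element of $S$ is a product of finitely many $\kappa(a)^{\pm1}$, which gives \eqref{P1}. If $\TT=\ZZ$, then $(e,1)$ is a product of finitely many $Z(a)^{\pm1}$, which gives \eqref{P2}.

Suppose that $\TT=\RR$. By \eqref{HOL}, the scalar function $|u|$ is within $C\mathcal D$ of the constant $\|u\|_2$ in $L^2(m)$. Applying \eqref{HOL} to two independent words $v,v'$ shows that $|e^{ib(\Delta_v-\Delta_{v'})}-1|\,|u(x')|$ has $L^2$ norm at most $C\mathcal D$. Finally $\Delta_v=\Delta_y+O(\theta^n)$ when the past $y$ ends with $v$. This gives \eqref{P2}.
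\end{proof}

Fix $\eta\in(0,1/4)$ and set
$$\alpha=\frac\eta{4w},\qquad R=s^{\frac12-\eta},\qquad b_0=s^{-\frac12+\alpha}.$$
The next lemma allows us to smooth the initial condition, both in time and in the group, at a scale close to $\sqrt s$.

\begin{lemma}\label{SMOOTH}
{\rm(a)} There exists $\alpha'>0$ such that $\|U_b(s)\|=O(s^{-\infty})$, uniformly over the frequencies with $b_0\le|b|\le s^{\alpha'}$.

{\rm(b)} Let $\rho$ be a probability on $B(CR)$. For every $k\ge1$, $|b|\le2b_0$ and $u\in\B$,
$$\big\|U_b(s)\big(u\otimes(\one_e-\rho)^{*k}\big)\big\|\le C_k\,s^{-k\alpha}\|u\| .$$
\end{lemma}
\begin{proof}
We use Lemma \ref{POINC} with $n=\lceil\log^2s\rceil$, so that $\theta^n=O(s^{-\infty})$.

(a) For small $\alpha'$, Hypothesis \ref{H2} gives $\mathfrak d(b)\ge cb_0$. By \eqref{LY} and \eqref{P2}, the function $\mathfrak e(s')=\|U_b(s')u\|_2^2$ satisfies
$$\mathfrak e'\le-cb_0^2n^{-2}\mathfrak e+O(s^{-\infty})\|u\|^2 .$$
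Since $sb_0^2=s^{2\alpha}$, we get $\mathfrak e(s/2)=O(s^{-\infty})\|u\|^2$. We then apply \eqref{LY} for the remaining time $s/2$.

(b) Let $L=s^{\frac12+\alpha}$, $\gamma\in B(L)$ and $y\in B(CR)$. The $i$-th coordinate of $\gamma y^{-1}\gamma^{-1}$ is a polynomial of weighted degree at most $w_i$ which vanishes for $y=e$. It is therefore $O(RL^{w_i-1})$, and
$$|\gamma y^{-1}\gamma^{-1}|\le CL(R/L)^{1/w}\le\ell:=Cs^{\frac12-3\alpha}.$$
For $h\in\ell^2(\Gamma)$, compare both $h(\gamma)$ and $h(\gamma y^{-1})$ with $h(z\gamma)$, and average over $z\in B(\ell)$. We have $z\gamma=z'\gamma y^{-1}$ with $z'\in B(2\ell)$, and $z\mapsto z'$ is injective. Since $|\pi(z)h-h|\le|z||\nabla h|$ and $\#B(2\ell)\le C\#B(\ell)$, we obtain
\begin{equation}\label{DECK}
\big|\one_{B(L)}(h-h*\rho)\big|\le C\ell\,|\nabla h| .
\end{equation}

Let $u_i(s')=U_b(s')(u\otimes(\one_e-\rho)^{*i})$. Right convolution commutes with $U_b$, so $u_{i+1}=u_i-u_i*\rho$. Set $a_i=\|u_i(is/k)\|$. By \eqref{LY}, there is a time $s'\in[is/k,(i+\frac12)s/k]$ such that $\mathcal E_b(u_i(s'))\le Ca_i^2/s$. Moreover $\|u_i(s')\|\le Ca_i$. Since $r\in L^2(m)$,
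$$\mathcal E_0(u_i(s'))^{1/2}\le\mathcal E_b(u_i(s'))^{1/2}+C|b|a_i\le Cb_0a_i .$$
By \eqref{P1} and \eqref{DECK},
$$\|\one_{B(L)}u_{i+1}(s')\|_2\le C\ell\,n\,b_0\,a_i\le Cs^{-\alpha}a_i .$$
On the other hand, $|u_0(s')(x)(\gamma)|\le\|u\|\,\PP_x(\kappa_{s'}=\gamma^{-1})$. So, by Lemma \ref{MOM}, the part of $u_{i+1}(s')$ outside $B(L)$ has $L^2$ norm $O(s^{-\infty})\|u\|$. Applying \eqref{LY} from time $s'$ to time $(i+1)s/k$, we get
$$a_{i+1}\le Cs^{-\alpha}a_i+O(s^{-\infty})\|u\| .$$
We conclude by induction on $i$.
\end{proof}

\subsection{A local limit theorem of every order}
The following statement is proved in Appendix \ref{sec:coeff}.
\begin{proposition}\label{EDGE}
There exist $\Phi_j\in\Sch(G\times\RR,\mathcal L(\B,\B))$ such that, for every $K$ and every $F\in\Sch(G\times\RR,\B)$, uniformly in $x$ and in $s=\eps^{-2}\ge1$,
$$\EE_x[F(x_s,\delta_\eps Y_s)]=\sum_{j<K}\eps^j\int\big(\Phi_j(z)F(\cdot,z)\big)(x)\,dz+O(|\eps|^K\|F\|_\Sch).$$
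Moreover $\Phi_j\circ\delta_{-1}=(-1)^j\Phi_j$, and $\Phi_0=q\,\Pi$ for a positive function $q$.
\end{proposition}
We now show that the same expansion holds at a single point of $\Gamma$.

\begin{proposition}\label{TLL}
Let $\eps=s^{-1/2}\le1$. For every $K$ and every $f\in\Sch(\TT,\B)$, uniformly in $x$, $\gamma\in\Gamma$ and $t\in\TT$,
\begin{multline*}
\EE_x\big[f(x_s,r_s-t)\one_{\kappa_s=\gamma}\big]\\
=\sum_{j<K}\eps^{D+1+j}\int_\TT\Big(\Phi_j\big(\delta_\eps(\gamma,t+t'-s\bar r)\big)f(\cdot,t')\Big)(x)\,dt'+O(\eps^{D+1+K}\|f\|_\Sch).
\end{multline*}
\end{proposition}
\begin{proof}
Call negligible a term which is $O(\eps^{D+1+K}\|f\|_\Sch)$. We shall choose $\eta$ small in terms of $K$, and then $k$ large in terms of $\eta$ and $K$. If $|\gamma|+|t-s\bar r|>s^{\frac12+\alpha}$, both sides are negligible, by Lemma \ref{MOM} and the decay of $f$ and $\Phi_j$. We assume the contrary from now on.

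\emph{Step 1: smoothing.} Let $\tilde f(b)\in\B$ be the Fourier transform of $f$ in time. The left hand side is
$$\frac1{2\pi}\int e^{-ibt}\,U_b(s)\big(\tilde f(b)\otimes\one_e\big)(x)(\gamma^{-1})\,db .$$
Let $\chi\in\Sch(\RR)$ have a Fourier transform $\tilde\chi$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We may insert the factor $\tilde\chi(b/b_0)$. Indeed, the frequencies $b_0\le|b|\le s^{\alpha'}$ are negligible by Lemma \ref{SMOOTH}(a). The larger ones are negligible because $\tilde f$ decays rapidly and $U_b(s)$ contracts the supremum norm.

Let $\psi\ge0$ be a bump function on $G$ with $\psi(e)>0$. Let $\rho$ be the multiple of $\psi\circ\delta_{1/R}$ whose sum over $\Gamma$ is $1$. By Lemma \ref{SMOOTH}(b), for large $k$, we may replace $\one_e$ by $\Xi=\one_e-(\one_e-\rho)^{*k}$. Up to negligible terms, we arrive at
\begin{equation}\label{SM}
\EE_x\big[f_0(x_s,r_s-t)\,\Xi(\kappa_s\gamma^{-1})\big],\qquad f_0(\cdot,y)=\int_\TT b_0\chi(b_0(y-t'))f(\cdot,t')\,dt' .
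\end{equation}

\emph{Step 2: Edgeworth expansion.} The function $\Xi$ is a linear combination of the $\rho^{*i}$, $1\le i\le k$. We extend it to $G$ by the formula $\rho^{*i}(z)=\sum_{y\in\Gamma}\rho^{*(i-1)}(y)\rho(zy^{-1})$. Since the law $\cdot_{1/R}$ is polynomial in $1/R$, the function $R^D\,\Xi\circ\delta_R$ stays in a bounded subset of $C_c^\infty(G)$. So \eqref{SM} equals $\EE_x[F(x_s,\delta_\eps Y_s)]$, where
$$F(\cdot,\delta_\eps(z,y))=f_0(\cdot,y+s\bar r-t)\,\Xi(z\gamma^{-1}).$$
We have $(\eps R)^{-1}=s^\eta$ and $b_0/\eps=s^\alpha$, and $\delta_\eps(\gamma,t-s\bar r)=O(s^{w\alpha})$. Thus any given Schwartz seminorm of $F$ is at most $C_ks^{A\eta}\|f\|_\Sch$, where $A$ depends on the seminorm but not on $\eta$ or $k$.

Apply Proposition \ref{EDGE} with $K'=D+K+3$ in place of $K$. Choose $\eta$ so that $A\eta\le1$ for the corresponding seminorm. The error is then negligible, and the term of index $j<K'$ is
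\begin{equation}\label{TERM}
\eps^{D+1+j}\int_G\int_\RR\Xi(z)\,\Phi_j\big(\delta_\eps(z\gamma,y+t-s\bar r)\big)f_0(\cdot,y)\,dy\,dz .
\end{equation}

\emph{Step 3: removing the smoothing.} The function $\chi$ has integral $1$ and all its other moments are null. Since $\eps/b_0=s^{-\alpha}$, Taylor's formula allows us to replace $f_0(\cdot,y)\,dy$ by $f(\cdot,y)\,dy$ on $\TT$, with a negligible error.

Next fix $y$ and let $H(z)=\Phi_j(\delta_\eps(z\gamma,y+t-s\bar r))$. The function $R^D(\Xi H)\circ\delta_R$ is bounded in $C_c^\infty(G)$, uniformly in $y$, $t$ and $\gamma$. By the Poisson summation formula,
$$\int_G\Xi H=\sum_\Gamma\Xi H+O(s^{-\infty})=H(e)-\sum_\Gamma(\one_e-\rho)^{*k}H+O(s^{-\infty}).$$
The last sum is an average, over $y_1,\dots,y_k$ in the support of $\rho$, of the mixed differences
$$\sum_{I\subset\{1,\dots,k\}}(-1)^{\#I}H\Big(\prod_{i\in I}y_i\Big).$$
As a function of $(\delta_\eps y_1,\dots,\delta_\eps y_k)$, the quantity $H(y_1\cdots y_k)$ has uniformly bounded derivatives on compact sets. Since $\delta_\eps y_i=O(s^{-\eta})$, these differences are $O(s^{-k\eta})$, which is negligible for large $k$.

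So \eqref{TERM} is the announced term of index $j$, up to a negligible error. The terms with $K\le j<K'$ are themselves negligible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{RENEW}]
By \eqref{CLOCK}, we must expand $\int_0^\infty\EE_x[F(x_s,\kappa_s,r_s-t)]\,ds$. By Lemma \ref{MOM}, the integrand is $O((s+t)^{-A})$ for every $A$ when $|t-s\bar r|\ge t/4$. We may thus insert a factor $\chi_0(1-s\bar r/t)$, where $\chi_0$ is smooth, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$.

We apply Proposition \ref{TLL} to each $F(\cdot,\gamma,\cdot)$, at a sufficiently high order, and sum over $\gamma$. Set $\tau=t^{-1/2}$, $s\bar r=t(1-\tau y)$ and $\varsigma=\sqrt{\bar r/(1-\tau y)}$, so that $\eps=\tau\varsigma$. The term of index $j$ becomes $\tau^D\Psi_j(\tau)$, where
$$\Psi_j(\tau)=\frac{\tau^j}{\bar r}\int_\RR\chi_0(\tau y)\,\varsigma^{D+1+j}\sum_\gamma\int_\TT\Phi_j\big(\delta_{\tau\varsigma}\gamma,\varsigma(y+\tau t')\big)F(\cdot,\gamma,t')\,dt'\,dy .$$
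This formula defines a smooth $\B$-valued function on $[-1,1]$, whose derivatives are bounded by seminorms of $F$. The change of variable $y\mapsto-y$ and the parity of $\Phi_j$ show that $\Psi_j$ is even. Taylor's formula therefore gives an expansion in powers of $\tau^2=1/t$. Finally $\Psi_j(0)=0$ for $j\ge1$, and
\[\Psi_0(0)=\bar r^{\frac D2-1}\int_\RR q(e,y)\,dy\ \int F .\qedhere\]
\end{proof}

\subsection{Proofs of Theorems \ref{POLY} and \ref{BILL}}\label{sub:end}
In Theorem \ref{POLY}, Gromov's theorem \cite{Gromov} provides a torsion-free nilpotent normal subgroup $\Gamma_0$ of finite index. We replace $\bar M$ by $\Gamma_0\backslash M$, and $\bar\mu$ by its normalized lift. The cover is still centered. Indeed, the lifted measure is invariant under $\Gamma/\Gamma_0$, so a homomorphism $\Gamma_0\to\RR$ has the same drift as the average of its conjugates, and this average extends to $\Gamma$. By Proposition \ref{MODEL}(b), Theorem \ref{RENEW} now applies in both settings.

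Let $\hat f_k$ and $\hat g_k$ be the conditional expectations of $\hat f$ and $\hat g$ given $x_{-k},\dots,x_k$. For each $(x,z)$, boundedly many indices $n$ contribute to \eqref{KEY}. So replacing $\hat f,\hat g$ by $\hat f_k,\hat g_k$ costs $O(\theta^k)$. For $t\ge C$, the terms with $n<0$ are null. The terms with $0\le n\le2k$ require $r_{2k+1}\ge t-C$, so they contribute $O(k^{C_A}t^{-A})$ for every $A$.

The functions $f^+=\hat f_k\circ\tilde\sigma^k$ and $g^+=\hat g_k\circ\tilde\sigma^k$ depend only on the future. The remaining terms of \eqref{KEY} add up to
$$\frac1{\bar r}\int\sum_{n\ge0}\mathcal P^nF_k(x,z-t)\,g^+(x,z)\,dm(x)\,dz ,$$
where
$$F_k(x,z)=\mathcal P^{2k+1}f^+(x,z)=\sum_{|v|=2k+1}p_{2k+1}(vx)\,\hat f_k\big(v,Z_{k+1}(\sigma^k(vx))z\big).$$
By the distortion bounds and the moments of $r$, each Schwartz seminorm of $F_k$ is at most polynomial in $k$. So is each moment in $z$ of $|g^+|$. We apply Theorem \ref{RENEW} to the right translate of $F_k$ by $z$, whose seminorms are polynomial in $k$ and $|z|$. We obtain numbers $c_{j,k}$ such that, for every $K$, uniformly in $k\ge1$ and $t\ge C$,
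\begin{equation}\label{APPROX}
C_t(f,g)=\sum_{j<K}c_{j,k}\,t^{-\frac D2-j}+O\big(k^{C_K}t^{-\frac D2-K}+\theta^k\big).
\end{equation}
Moreover $c_{0,k}=c\int f\,d\nu\int g\,d\nu$, with $c>0$ independent of $f$, $g$ and $k$.

It remains to remove the dependence on $k$. Let $t_k=\lceil e^{\sqrt k}\rceil$. Subtract the formulas \eqref{APPROX} for $k$ and $k+1$ at the times $t_k,2t_k,\dots,Kt_k$. Inverting a fixed Vandermonde matrix gives
$$|c_{j,k+1}-c_{j,k}|\le Ck^{C_K}t_k^{j-K}\qquad(j<K).$$
So $c_{j,k}$ converges to a limit $c_j(f,g)$, and $|c_j(f,g)-c_{j,k}|\le Ck^{C_K+1}t_k^{j-K}$. Taking $k=\lceil\log^2t\rceil$ in \eqref{APPROX}, we get \eqref{I2} with an extra power of $\log t$ in the error. We remove it by using $K+1$ in place of $K$.\qed

\appendix
\section{Covers with polynomial growth: about the coefficients $\Phi_j$}\label{sec:coeff}
We prove Proposition \ref{EDGE} by an expansion with two time scales. We allow $\eps$ to be negative. Let $\mathfrak D$ be the algebra of differential operators on $G\times\RR$ whose coefficients are polynomials with values in $\mathcal L(\B,\B)$. Set $\mathcal R=(1-P)^{-1}(1-\Pi)$.

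\subsection*{The generator}
The process $(x_s,\delta_\eps Y_s)$ has generator
$$\mathcal G_\eps F(x,z)=\sum_ap(ax)F\big(ax,(\delta_\eps Z(ax))\cdot_\eps z\big)-F(x,z)-\eps\bar r\partial_0F(x,z).$$
Its semigroup contracts the supremum norm. The map $z\mapsto(\delta_\eps Z)\cdot_\eps z$ and its inverse are polynomial in $(\eps,Z,z)$, and $Z$ has moments of every order. So Taylor's formula in $\eps$ provides $P_i\in\mathfrak D$ such that, for every $n$,
\begin{equation}\label{TAYLOR}
\Big\|\mathcal G_\eps F-(P-1)F-\sum_{i=1}^n\eps^iP_iF\Big\|_\infty\le|\eps|^{n+1}\|F\|_\Sch .
\end{equation}

Let $V_i^\eps=V_i+\eps V_i'+\cdots$ be the right invariant field of the law $\cdot_\eps$ in the $i$-th direction. In particular $V_0^\eps=\partial_0$. In coordinates of the second kind, left translation by $\delta_\eps Z$ is an ordered product of the flows $\exp(\eps^{w_i}Z_iV_i^\eps)$, where $Z_i$ now denotes the $i$-th coordinate of $Z$. Hence
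$$P_1=\sum_{w_i=1}P(Z_i\,\cdot)V_i-\bar rV_0 ,$$
and $\Pi P_1\Pi=0$ by the centering. At order $2$, the term $\sum_{w_i=1}Z_iV_i'$ has mean zero for the same reason. Therefore
$$\mathcal L:=\Pi(P_2+P_1\mathcal RP_1)\Pi=\frac12\sum_{w_i=w_j=1}\Sigma_{ij}V_iV_j+V_* ,$$
where $\Sigma$ is symmetric and $V_*$ is a right invariant field of weight $2$ for the law $\cdot_0$.

For a real vector $\xi$, set $\psi=\sum_{w_i=1}\xi_iZ_i$ and $\chi=\mathcal RP\psi$. Then
$$\Sigma(\xi,\xi)=\int(\psi^2+2\psi\chi)\,dm=\int(\psi+\chi-\chi\circ\sigma)^2\,dm .$$
If this is null, then $\psi$ is a continuous coboundary. Integrating gives $\xi_0=0$. Evaluating at the fixed points of $\sigma$ then shows that a homomorphism $\Gamma\to\RR$ vanishes on $\kappa(\A)$, so that $\xi=0$. Thus $\Sigma$ is positive definite.

\subsection*{The limit semigroup}
The operator $\mathcal L$ generates a diffusion on the graded group, whose coordinates are iterated Stratonovich integrals. Let $q_\tau$ be its law at time $\tau$. The moments of $q_\tau$ are bounded for bounded $\tau$. The operator $e^{\tau\mathcal L}$ and its transpose are convolutions which commute with left invariant fields. They are therefore bounded on the Schwartz space, uniformly for $\tau\le1$.

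By H\"ormander's theorem \cite{Horm}, the equation satisfied by $(\tau,z)\mapsto q_\tau(z)$ is hypoelliptic. It is also invariant under right translations. By the closed graph theorem, the right invariant derivatives of $q$ at $(\tau,z)$ are bounded by the mass of $q$ in the translate by $z$ of a fixed neighbourhood. This mass decays faster than any power of $z$. So $q_\tau$ is a Schwartz function, locally uniformly in $\tau>0$.

By the support theorem \cite{StV}, $q_{1/2}$ has full support. It is thus positive on a dense open set, and $q:=q_1=q_{1/2}*q_{1/2}$ is positive everywhere.

\subsection*{The expansion}
We look for functions $A_j(\tau)$ and $B_j(s)$ with values in $\Sch(G\times\RR,\B)$, null for $j<0$, such that $B_j$ decays exponentially and
\begin{gather}
\partial_\tau A_{j-2}=(P-1)A_j+\sum_{i\ge1}P_iA_{j-i},\label{SLOW}\\
\partial_sB_j=(P-1)B_j+\sum_{i\ge1}P_iB_{j-i},\label{FAST}\\
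A_j(0)+B_j(0)=\one_{j=0}F.\label{INIT}
\end{gather}
Let $a_j=\Pi A_j$. The component of \eqref{SLOW} in $\ker\Pi$ reads
$$A_j=a_j+\mathcal R\Big(\sum_{i\ge1}P_iA_{j-i}-\partial_\tau A_{j-2}\Big).$$
Apply $\Pi$ to \eqref{SLOW} at index $j+2$, and use $\Pi P_1\Pi=0$. By induction, \eqref{SLOW} is equivalent to a triangular system
$$\partial_\tau a_j=\mathcal La_j+\sum_{i<j}\mathcal D_{j,i}a_i,\qquad A_j=a_j+\sum_{i<j}\mathcal D'_{j,i}a_i ,$$
with $\mathcal D_{j,i},\mathcal D'_{j,i}\in\mathfrak D$, the former being scalar.

Suppose that the terms of index less than $j$ are constructed. They determine $(1-\Pi)A_j(0)$, and so $(1-\Pi)B_j(0)$ by \eqref{INIT}. Duhamel's formula in $\ker\Pi$ then gives $(1-\Pi)B_j(s)$, which decays exponentially. We set
$$\Pi B_j(s)=-\int_s^\infty\Pi\sum_{i\ge1}P_iB_{j-i}(s')\,ds' .$$
Equation \eqref{INIT} now gives $a_j(0)$, and the triangular system gives $a_j(\tau)$. By induction, $a_j(0)$ and $B_j(s)$ are images of $F$ by elements of $\mathfrak D$.

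Let $W(s)=\sum_{j\le K+1}\eps^j(A_j(\eps^2s)+B_j(s))$. Then $W(0)=F$. By \eqref{TAYLOR}, $\|(\partial_s-\mathcal G_\eps)W\|_\infty\le|\eps|^{K+2}\|F\|_\Sch$ for $s\le\eps^{-2}$. Since the semigroup is a contraction, we get at time $s=\eps^{-2}$
$$\EE_x[F(x_s,\delta_\eps Y_s)]=\sum_{j<K}\eps^jA_j(1)(x,0)+O(|\eps|^K\|F\|_\Sch).$$

\subsection*{The kernels}
We have $A_0(1)(\cdot,0)=\int q\,\Pi F$, so $\Phi_0=q\Pi$. In general, $A_j(1)(\cdot,0)$ is a finite sum of integrals, over simplices $\tau_0+\dots+\tau_l=1$, of expressions
$$\big(\mathcal D_0\,e^{\tau_0\mathcal L}\,\mathcal D_1\cdots e^{\tau_l\mathcal L}\,\mathcal D_{l+1}F\big)(0),\qquad\mathcal D_i\in\mathfrak D .$$
To find the kernel of such an expression, apply the transposed operators one after the other to the Dirac mass at $0$.

Consider the class of finite sums of derivatives of measures having moments of every order. It contains the Dirac mass and is stable under differential operators with polynomial coefficients. Derivatives can be expressed through left invariant fields, or through right invariant fields, with polynomial coefficients. So the class is stable under convolution with $q_\tau$, uniformly for $\tau\le1$. For the same reason, this convolution sends it into the Schwartz space, uniformly for $\tau\in[\frac1{l+1},1]$. One of the $\tau_i$ lies in this interval, and the subsequent operators preserve the Schwartz space. Hence the kernel $\Phi_j$ is a Schwartz function.

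Finally, the $\Phi_j$ do not depend on the sign of $\eps$, and $F\circ\delta_{-\eps}=(F\circ\delta_{-1})\circ\delta_\eps$. By uniqueness of the expansion, $\Phi_j\circ\delta_{-1}=(-1)^j\Phi_j$.\qed

\begin{thebibliography}{99}
\bibitem{AD} J. Aaronson, M. Denker, Local limit theorems for partial sums of stationary sequences generated by Gibbs--Markov maps, Stoch. Dyn. 1 (2001).
\bibitem{Alex} G. Alexopoulos, Random walks on discrete groups of polynomial volume growth, Ann. Probab. 30 (2002).
\bibitem{Bowen} R. Bowen, Symbolic dynamics for hyperbolic flows, Amer. J. Math. 95 (1973).
\bibitem{BR} R. Bowen, D. Ruelle, The ergodic theory of Axiom A flows, Invent. Math. 29 (1975).
\bibitem{BZ} J. Brieussel, T. Zheng, Speed of random walks, isoperimetry and compression of finitely generated groups, Ann. of Math. 193 (2021).
\bibitem{CLM} M. Ceki\'c, T. Lefeuvre, S. Mu\~noz-Thon, Decay of correlations on Abelian covers of isometric extensions of volume-preserving Anosov flows, arXiv:2603.06379.
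\bibitem{CG} L. Corwin, F. Greenleaf, Representations of nilpotent Lie groups and their applications, Part I, Cambridge Univ. Press, 1990.
\bibitem{Dolgo} D. Dolgopyat, Prevalence of rapid mixing in hyperbolic flows, Ergodic Theory Dynam. Systems 18 (1998).
\bibitem{DNP} D. Dolgopyat, P. N\'andori, F. P\`ene, Asymptotic expansion of correlation functions for $\ZZ^d$ covers of hyperbolic flows, Ann. Inst. H. Poincar\'e Probab. Stat. 58 (2022).
\bibitem{DS} R. Dougall, R. Sharp, Anosov flows, growth rates on covers and group extensions of subshifts, Invent. Math. 223 (2021).
\bibitem{Eb} P. Eberlein, Geodesic flows on negatively curved manifolds II, Trans. Amer. Math. Soc. 178 (1973).
\bibitem{GT} J. Gomez, D. Terhesiu, On multidimensional infinite dihedral group extensions of Gibbs Markov maps, arXiv:2601.08961.
\bibitem{Gromov} M. Gromov, Groups of polynomial growth and expanding maps, Publ. Math. IH\'ES 53 (1981).
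\bibitem{Guiv} Y. Guivarc'h, Croissance polynomiale et p\'eriodes des fonctions harmoniques, Bull. Soc. Math. France 101 (1973).
\bibitem{Horm} L. H\"ormander, Hypoelliptic second order differential equations, Acta Math. 119 (1967).
\bibitem{K1} A. Katsuda, An extension of the Floquet--Bloch theory to nilpotent groups and its applications, arXiv:2509.16848.
\bibitem{K2} A. Katsuda, Heat kernel and closed geodesic asymptotics for nilpotent coverings, arXiv:2607.13890.
\bibitem{Kor} A. Korepanov, Equidistribution for nonuniformly expanding dynamical systems, and application to the almost sure invariance principle, Comm. Math. Phys. 359 (2018).
\bibitem{Lalley} S. Lalley, Regenerative representation for one-dimensional Gibbs states, Ann. Probab. 14 (1986).
\bibitem{Liv} C. Liverani, On contact Anosov flows, Ann. of Math. 159 (2004).
\bibitem{Mathieu} P. Mathieu, Carne--Varopoulos bounds for centered random walks, Ann. Probab. 34 (2006).
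\bibitem{Namba} R. Namba, Edgeworth expansions for centered random walks on covering graphs of polynomial volume growth, J. Theoret. Probab. 35 (2022).
\bibitem{Nash} J. Nash, Continuity of solutions of parabolic and elliptic equations, Amer. J. Math. 80 (1958).
\bibitem{Norris} J. Norris, Long-time behaviour of heat flow: global estimates and exact asymptotics, Arch. Rational Mech. Anal. 140 (1997).
\bibitem{OP} H. Oh, W. Pan, Local mixing and invariant measures for horospherical subgroups on abelian covers, Int. Math. Res. Not. (2019).
\bibitem{PP} W. Parry, M. Pollicott, Zeta functions and the periodic orbit structure of hyperbolic dynamics, Ast\'erisque 187--188 (1990).
\bibitem{Pene} F. P\`ene, Mixing and decorrelation in infinite measure: the case of the periodic Sinai billiard, Ann. Inst. H. Poincar\'e Probab. Stat. 55 (2019). Numbering as in the arXiv version of June 2017.
\bibitem{PS1} C. Pittet, L. Saloff-Coste, On the stability of the behavior of random walks on groups, J. Geom. Anal. 10 (2000).
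\bibitem{PS2} C. Pittet, L. Saloff-Coste, On random walks on wreath products, Ann. Probab. 30 (2002).
\bibitem{St} M. Stadlbauer, An extension of Kesten's criterion for amenability to topological Markov chains, Adv. Math. 235 (2013).
\bibitem{StV} D. Stroock, S. Varadhan, On the support of diffusion processes with applications to the strong maximum principle, Proc. Sixth Berkeley Symp., vol. III (1972).
\bibitem{SV} D. Sz\'asz, T. Varj\'u, Local limit theorem for the Lorentz process and its recurrence in the plane, Ergodic Theory Dynam. Systems 24 (2004).
\bibitem{VSC} N. Varopoulos, L. Saloff-Coste, T. Coulhon, Analysis and geometry on groups, Cambridge Univ. Press, 1992.
\bibitem{young} L.-S. Young, Statistical properties of dynamical systems with some hyperbolicity, Ann. of Math. 147 (1998).
\end{thebibliography}

\end{document}
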